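\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Pair correlation of quadratic polynomials]{The pair correlation of quadratic polynomials modulo one and the Hausdorff measure of the exceptional set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P(n)=\alpha n^2+\beta n$. We prove that, unless $P$ has an approximate period, the pair correlation of $P(1),\dots,P(N)$ modulo one is Poissonian once the pairs with a single value of $m+n$ are removed. The estimate is uniform in both coefficients. When $\alpha$ has irrationality exponent less than $3$, it gives a necessary and sufficient condition on $\beta$ for Poissonian pair correlation. This condition holds for every quadratic polynomial with real algebraic coefficients and irrational leading coefficient. Further consequences are a sharp result for $\alpha n^2$ in short intervals, an unaveraged limit for the sequences studied by Zelditch and by Marklof and Yesha, and a zero-infinity law for the Hausdorff measure of the set of exceptional $(\alpha,\beta)$, which has dimension $5/3$.
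\end{abstract}

\maketitle

\section{Introduction}

\noindent Uniform distribution describes how a sequence fills intervals of fixed length. A finer question is how its first $N$ terms are arranged at the scale $1/N$ of their mean spacing. For polynomial sequences the first question was answered by Weyl \cite{Weyl}.

\begin{thm}[Weyl, 1916]
If a real polynomial $P$ has an irrational coefficient other than its constant term, then $(P(n))_{n\ge1}$ is uniformly distributed modulo one.
\end{thm}

The simplest statistic at the finer scale is the pair correlation. Throughout the paper
\[
P(n)=\alpha n^2+\beta n,\qquad
R_N(s):=\frac1N\,\#\Big\{1\le m\ne n\le N:\ \|P(m)-P(n)\|\le \frac sN\Big\}.
\]
We say that $P$ has \emph{Poissonian pair correlation} if $R_N(s)\to2s$ for every $s>0$, as happens almost surely for independent uniform points. Values of quadratic polynomials occur as energy levels of integrable quantum systems, so this is a test case for the conjecture of Berry and Tabor \cite{BerryTabor}.

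\smallskip
\noindent{\bf Notation.} We write $\|x\|$ for the distance from $x$ to $\Z$, $e(x)=e^{2\pi ix}$, and $\widehat W(\xi)=\int W(x)e(-x\xi)\,dx$. The symbol $X\ll Y$ means $X=O(Y)$. The letter $p$ denotes a prime, and $\tau(n)$ and $\omega(n)$ count the divisors and the distinct prime factors of $n$. The \emph{irrationality exponent} $\kappa(\alpha)$ of an irrational $\alpha$ is the infimum of those $\kappa$ for which $\|q\alpha\|\gg q^{1-\kappa}$ for all $q\in\N$. A \emph{dimension function} is a continuous increasing function $f:\R_+\to\R_+$ that tends to $0$ at $0$, and $\HH^f$ is the corresponding Hausdorff measure.
\smallskip

The case $\beta=0$ has been studied intensively, beginning with the following result.

\begin{thm}[Rudnick--Sarnak, \cite{RS}]
For almost every $\alpha$, the polynomial $\alpha n^2$ has Poissonian pair correlation.
\end{thm}

Other proofs were given by Marklof and Str\"ombergsson \cite{MS} and by Heath-Brown \cite{HB}. Aistleitner, Larcher and Lewko \cite{ALL} bounded the Hausdorff dimension of the exceptional set. It was conjectured in \cite{RS,HB} that $\kappa(\alpha)=2$ is sufficient, and Truelsen \cite{Truelsen} showed that a conjecture on divisor sums would make $\kappa(\alpha)<3$ sufficient. A recent preprint proves this, using Hecke averages and equidistribution on closed horocycles.

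\begin{thm}[{\cite[Theorem 1.1]{Quad}}]\label{known}
If $\alpha$ is irrational and $\kappa(\alpha)<3$, then $\alpha n^2$ has Poissonian pair correlation.
\end{thm}

Much less is known in the presence of a linear term. With $u=m-n$ and $v=m+n$ we have
\begin{equation}\label{factor}
P(m)-P(n)=u(\alpha v+\beta),
\end{equation}
and for $\beta\neq0$ this is no longer a function of the product $uv$. Zelditch \cite{Zelditch} obtained results on average over the coefficients. Marklof and Yesha \cite{MY} obtained results under explicit Diophantine conditions, for coefficients proportional to $1/N$ and for an averaged pair correlation. To our knowledge, no Diophantine condition has been shown to give Poissonian pair correlation for a fixed $P$ with $1,\alpha,\beta$ linearly independent over $\Q$.

Two kinds of symmetry can spoil the Poisson law. The first is an approximate translation $n\mapsto n+\ell$. Given $0<\eta<1$, we call $(\alpha,\beta)$ \emph{$\eta$-aperiodic at scale $N$} if there is no integer $\ell$ with
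\begin{equation}\label{period}
1\le \ell\le N^{1+\eta},\qquad \|\alpha\ell\|\le N^{-2+\eta},\qquad \|\beta\ell\|\le N^{-1+\eta}.
\end{equation}
The second is an approximate reflection $n\mapsto v-n$. To measure its effect, put
\[
J_v:=\#\Big\{1\le n<m\le N:\ m+n=v,\ \|P(m)-P(n)\|\le\frac sN\Big\},\qquad
Q_N(s):=\frac2N\max_v J_v .
\]
Our main result says that there is no other obstruction.

\begin{thm}\label{main}
Fix $0<\eta<1$ and $s>0$. Then
\[
R_N(s)=2s+Q_N(s)+o(1)\qquad(N\to\infty),
\]
uniformly over all $(\alpha,\beta)\in\R^2$ that are $\eta$-aperiodic at scale $N$.
\end{thm}

The exponents in \eqref{period} are the natural ones. Indeed, suppose that $\ell\le N/2$, $\|\alpha\ell\|=o(N^{-2})$ and $\|\beta\ell\|=o(N^{-1})$. Then the pairs with $m-n=\pm\ell$ give $R_N(s)-Q_N(s)\ge1-o(1)$ for every $s>0$.

\subsection{Some consequences of Theorem \ref{main}}
For fixed coefficients we obtain an exact criterion. Its case $\beta=0$ recovers Theorem \ref{known}, which our proof does not use.

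\begin{cor}\label{criterion}
Let $\alpha$ be irrational with $\kappa(\alpha)<3$, and let $\beta\in\R$. More generally, let $(\alpha,\beta)$ be $\eta$-aperiodic at all large scales, for some $\eta$. Then $\alpha n^2+\beta n$ has Poissonian pair correlation if and only if, for every $r\in\N$,
\begin{equation}\label{noreflection}
v^2\,\|r(\alpha v+\beta)\|\to\infty\qquad\text{as } v\to+\infty,\quad v\equiv r \pmod 2.
\end{equation}
\end{cor}

\begin{cor}\label{algebraic}
If $\alpha,\beta$ are real algebraic numbers and $\alpha$ is irrational, then $\alpha n^2+\beta n$ has Poissonian pair correlation.
\end{cor}

This applies, for example, to $\sqrt2\,n^2+\sqrt3\,n$. Since Theorem \ref{main} is uniform, the coefficients may also vary with $N$. This gives new information about $\alpha n^2$ itself.

\begin{cor}\label{short}
Let $\alpha$ be irrational with $\kappa=\kappa(\alpha)<3$, and let $\theta>(\kappa-1)/2$. For every $s>0$, the pair correlation $R_N(s)$ of the points $\alpha n^2$, $M<n\le M+N$, tends to $2s$ as $N\to\infty$, uniformly over integers $0\le M\le N^{1/\theta}$. This is false for $0<\theta<(\kappa-1)/2$.
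\end{cor}

Thus, for an algebraic irrational $\alpha$, the Poisson law holds in all intervals $(M,M+M^{1/2+\varepsilon}]$, and $1/2$ cannot be lowered. The next corollary concerns the sequences considered in \cite{Zelditch,MY}, now without averaging. Part (i) covers the example $(n-\sqrt2)^2/(2N)$ of \cite{MY}.

\begin{cor}\label{quantum}
Let $b\ne0$ and $c$ be real, and let $R_N(s)$ be the pair correlation of the points $b(n-c)^2/(2N)$, $1\le n\le N$.
\begin{itemize}
\item[(i)] If $b$ is rational and $c$ is irrational with $\kappa(c)<\infty$, then $R_N(s)\to2s$ for all $s>0$.
\item[(ii)] If $b$ is irrational with $\kappa(b)<\infty$, then $R_N(s)\to 2s$ for all $s>0$ as $N\to\infty$ outside a set that has $O(X^{1-\delta})$ elements up to $X$, for some $\delta>0$.
\end{itemize}
\end{cor}

Finally, let $E$ be the set of $(\alpha,\beta)\in\R^2$ for which $P$ does not have Poissonian pair correlation.

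\begin{cor}\label{hausdorff}
Let $f$ be a dimension function such that $f(t)/t$ is also a dimension function, and such that $f(t)/t^2$ increases to $\infty$ as $t$ decreases to $0$. Then
\[
\HH^f(E)=\begin{cases}
0 & \text{if }\ \sum\limits_{v} v^4f(v^{-3})<\infty;\\[2ex]
\infty & \text{if }\ \sum\limits_{v} v^4f(v^{-3})=\infty.
\end{cases}
\]
In particular, $E$ has Hausdorff dimension $5/3$.
\end{cor}

We do not classify the pairs that have approximate periods at infinitely many scales, and we say nothing about higher correlations.

The proof starts by detecting the smallness of \eqref{factor} with a frequency $k$. The phase $ku(\alpha v+\beta)$ depends on $k$ and $u$ only through $\ell=ku$, and summation over $v$ confines $\ell$ to a Bohr set. We are left with a divisor sum over this set, twisted by $e(\beta\ell)$, in which both divisors have size $N$. We show that $u$ can be moved down by a power of $\log N$ at negligible cost. The unbalanced sum can then be large only if $\beta\ell$ is close to an integer on too much of the Bohr set, and this forces a reflection.

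The step that moves $u$ uses an oscillating version of Hooley's function $\Delta$ \cite{Hooley}. The idea of bounding such a function in mean square, and then applying Cauchy's inequality on a sparse support, is taken from de la Bret\`eche and Tenenbaum \cite{BT1,BT2}. The sparseness comes from Erd\H os's argument for the multiplication table \cite{Erdos}. The lattices $\Lambda_u$ below were used by Heath-Brown \cite{HB} for $\beta=0$.

\section{Lattices, divisors and pair correlation}

We begin with a standard consequence of Minkowski's second theorem.

\begin{lem}\label{lattice}
Let $K\subset\R^d$ be convex, bounded and symmetric about $0$. If $K$ contains $d$ linearly independent points of a lattice $\Gamma$, then $\#(K\cap\Gamma)\ll_d \vol(K)/\operatorname{covol}(\Gamma)$.
\end{lem}

\begin{lem}\label{multiples}
Let $\gamma\in\R$, and suppose that $\|\gamma t\|\le\delta$ for each of $J\ge1$ integers $t\in[1,T]$. Then either $J\ll\delta T$, or these integers have a common divisor $t_0\le T/J$ with $\|\gamma t_0\|\le\delta/J$.
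\end{lem}

\begin{proof}
Each $t$ gives a point $(t,\gamma t-b)$ of a unimodular lattice in $[-T,T]\times[-\delta,\delta]$. If these points span the plane, apply Lemma \ref{lattice}. Otherwise they are distinct positive multiples of one lattice point, and the largest multiplier is at least $J$.
\end{proof}

We apply this to \eqref{factor}, noting that $u\equiv v\pmod 2$ and $0<u<\min(v,N)$. If $J_v$ exceeds a constant depending on $s$, then $J_v<v\le2N$ and there is an integer $r$ with
\begin{equation}\label{heavy}
1\le r\le \frac N{J_v},\qquad \|r(\alpha v+\beta)\|\le\frac{s}{NJ_v},\qquad r\text{ odd if $v$ is odd}.
\end{equation}

For $\cV\subset\Z$, define a measure on $[0,\infty)\times\R^2$ by
\[
\mathfrak m_N^{\cV}:=\frac1N\sum_{u\ge1}\ \sum_{v\in\Z\setminus\cV}\ \sum_{b\in\Z}\delta_{\left(u/N,\ v/N,\ N(u(\alpha v+\beta)-b)\right)} .
\]
Theorem \ref{main} is a consequence of the following statement about these measures.

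\begin{thm}\label{measures}
Fix $\eta$. Let $N\to\infty$ along a sequence, and let $(\alpha,\beta)$, which may depend on $N$, be $\eta$-aperiodic at scale $N$. Then there are sets $\cV_N\subset\Z$, each with at most one element, such that $\mathfrak m_N^{\cV_N}(B)\to\vol(B)$ for every bounded Borel set $B\subset[0,\infty)\times\R^2$ whose boundary is null.
\end{thm}

\begin{proof}[Deduction of Theorem \ref{main}]
It suffices to argue along an arbitrary sequence. The conclusion of Theorem \ref{measures} persists if a bounded number of integers is added to $\cV_N$, because the points with a given $v$ lie in arbitrarily thin slabs.

The pairs $1\le n<m\le N$ correspond to the pairs $u\equiv v\pmod 2$ with $0<u<v\le2N-u$, and
\begin{equation}\label{parity}
\one_{u\equiv v\ (2)}=1-\one_{2\mid u}-\one_{2\mid v}+2\cdot\one_{2\mid u}\one_{2\mid v}.
\end{equation}
For $i,j\in\{1,2\}$, the substitution $u=iu'$, $v=jv'$ replaces $(\alpha,\beta)$ by $(ij\alpha,i\beta)$, which is $\eta/2$-aperiodic for large $N$. Apply Theorem \ref{measures} to these four pairs. Let $\cV$ consist of the resulting values of $v$, of which there are at most four, and of one value that maximises $J_v$. The triangle $0<x<y\le 2-x$ has area $1$. Hence the number of $(u,v)$ in the above range with
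\[
i\mid u,\qquad j\mid v,\qquad v\notin\cV,\qquad \|u(\alpha v+\beta)\|\le s/N
\]
is $(2s/(ij)+o(1))N$. By \eqref{parity},
\[
R_N(s)=2s+\frac2N\sum_{v\in\cV}J_v+o(1).
\]

It remains to show that $J_v\ge N/\log N$ for at most one $v$. Suppose that this holds for both $v$ and $v'\ne v$. Take $r,r'$ from \eqref{heavy} and put $\ell=rr'|v-v'|\le2N(\log N)^2$. Then
\[
\pm\alpha\ell=rr'\big((\alpha v+\beta)-(\alpha v'+\beta)\big),\qquad
\pm\beta\ell=rr'\big(v(\alpha v'+\beta)-v'(\alpha v+\beta)\big).
\]
So $\|\alpha\ell\|\ll(\log N)^2N^{-2}$ and $\|\beta\ell\|\ll(\log N)^2N^{-1}$, contrary to aperiodicity.
\end{proof}

\subsection{The concentration of divisors}
Put
\[
\Delta(n):=\sup_t\#\{d\mid n:\ t<\log d\le t+1\},\qquad
\Delta^*(n):=\sup_t\int_t^{t+1}|G_n(x)|\,dx,
\]
where
\[
G_n(t):=\sum_{d\mid n}G(t-\log d),\qquad G(t):=(1-t)e^{-t}\,\one_{t>0}.
\]
The kernel $G$ has integral zero, and $\Delta^*$ controls divisor sums whose weight has the same property.

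\begin{lem}\label{oscillate}
Let $\psi\in C^1(\R)$ be supported in an interval of length $h\ge1$, with $|\psi|,|\psi'|\le1$ and $\int\psi=0$. Then $\sum_{d\mid n}\psi(\log d)\ll h^2\Delta^*(n)$.
\end{lem}

\begin{proof}
The function $\Psi(t)=\int_{-\infty}^t\psi$ is supported in the same interval, and $|\Psi|\le h$. Integration by parts gives
\[
\int G\,(\Psi-2\psi+\psi')=\int_0^\infty(1-t)\big(e^{-t}\Psi(t)\big)''\,dt=-\psi(0).
\]
Translating and summing, we get $\sum_{d\mid n}\psi(\log d)=-\int G_n\,(\Psi-2\psi+\psi')$.
\end{proof}

Call $F:\N\to[0,\infty)$ \emph{admissible} if $F(mn)\le\tau(m)^2F(n)$ whenever $(m,n)=1$, and write
\[
\cM(F):=\frac1{\log N}\sum_{n\le N}\frac{F(n)}n .
\]
The next proof uses the method of moments and differential inequalities of Hall and Tenenbaum \cite[Chapter 7]{HT}. The bound for $\Delta$ is classical, and \cite{BT1} contains the analogue of the second bound for twists by characters.

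\begin{lem}\label{means}
The functions $\Delta$ and $(\Delta^*)^2$ are admissible. For every $\varepsilon>0$,
\[
\cM(\Delta)\ll(\log N)^\varepsilon,\qquad \cM\big((\Delta^*)^2\big)\ll(\log N)^\varepsilon .
\]
\end{lem}

\begin{proof}
In the first case put $\nu=1$ and $\lambda_n=\sum_{d\mid n}\delta_{\log d}$. In the second put $\nu=2$ and $\lambda_n=|G_n(t)|\,dt$. Let $D_n(t)=\lambda_n((t,t+1])$, so that the function in question is $F(n)=\sup_tD_n(t)^\nu$. For coprime $m,n$ we have
\begin{equation}\label{subadd}
D_{mn}(t)\le\sum_{d\mid m}D_n(t-\log d),
\end{equation}
so $F$ is admissible.

Let $M_j(n)=\int D_n^j$. Since $D_n(t)\le D_n(t')+D_n(t'+1)$ for $t-1\le t'\le t$, we have $D_n(t)^j\ll_j\int_{t-1}^{t+1}D_n^j$. With Mertens' theorem this gives
\begin{equation}\label{local}
\sup_tD_n(t)^j\ll_j M_j(n),\qquad \sum_p\frac{\log p}pD_n(t-\log p)^j\ll_j M_j(n).
\end{equation}

Let $\sum^\flat$ denote a sum over squarefree $n$, and let $0<\sigma\le1$. We first show that
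\begin{equation}\label{first}
K(\sigma):={\sum_n}^\flat\frac{M_1(n)^\nu}{n^{1+\sigma}}\ll\sigma^{-1-\nu}.
\end{equation}
For $\nu=1$ this is clear, since $M_1=\tau$. For $\nu=2$, note that $\int G(t)e^{-i\theta t}dt=i\theta/(1+i\theta)^2$. By Plancherel's theorem,
\begin{align*}
{\sum_n}^\flat\frac1{n^{1+\sigma}}\int G_n^2
&=\frac1{2\pi}\int\frac{\theta^2}{(1+\theta^2)^2}\prod_p\Big(1+\frac{|1+p^{i\theta}|^2}{p^{1+\sigma}}\Big)d\theta\\
&\ll\zeta(1+\sigma)^2\int\frac{\theta^2\,|\zeta(1+\sigma+i\theta)|^2}{(1+\theta^2)^2}\,d\theta\ll\sigma^{-2},
\end{align*}
because $\zeta(1+\sigma+i\theta)\ll|\theta|^{-1}+\log(2+|\theta|)$. Now $G_n$ vanishes for $t\le0$, and $|G_n(t)|\le n^2(1+t)e^{-t}$ for $t>0$. Cauchy's inequality on $[0,3\log n]$ therefore gives $M_1(n)^2\ll1+(\log n)\int G_n^2$. Since $\log n\ll\sigma^{-1}n^{\sigma/2}$, we obtain \eqref{first}.

Fix an integer $J\ge3$. Put $c=\nu/J<1$ and $\Phi(\sigma)=\sum^\flat M_J(n)^cn^{-1-\sigma}$, which converges by \eqref{subadd}. For $p\nmid n$, \eqref{subadd} gives $M_J(np)\le2M_J(n)+X(n,p)$, where
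\[
X(n,p)=\sum_{0<j<J}\binom Jj\int D_n(t)^jD_n(t-\log p)^{J-j}\,dt.
\]
By \eqref{local} and H\"older's inequality,
\[
\sum_p\frac{\log p}pX(n,p)\ll\sum_{0<j<J}M_j(n)M_{J-j}(n)\ll M_1(n)^{\frac J{J-1}}M_J(n)^{\frac{J-2}{J-1}} .
\]
We also have $\sum_p(\log p)p^{-1-\sigma}\le-\zeta'(1+\sigma)/\zeta(1+\sigma)\le1/\sigma$. Applying H\"older's inequality first in $p$ and then in $n$, we find that
\[
-\Phi'(\sigma)={\sum_n}^\flat\sum_{p\nmid n}\frac{M_J(np)^c\log p}{(np)^{1+\sigma}}
\le\frac{2^c}\sigma\Phi(\sigma)+O\Big(\sigma^{c-1}K(\sigma)^{\frac1{J-1}}\Phi(\sigma)^{\frac{J-2}{J-1}}\Big).
\]
Put $Z=\Phi^{1/(J-1)}$, $a=2^c/(J-1)$ and $b=(1+c)/(J-1)$. In view of \eqref{first}, the last inequality reads $-(\sigma^aZ)'\le O(\sigma^{a-b-1})$. As $2^c<1+c$, we have $a<b$, and integration from $\sigma$ to $1$ gives $Z\ll\sigma^{-b}$. Thus $\Phi(\sigma)\ll\sigma^{-1-c}$.

By \eqref{local} we have $F(n)\ll M_J(n)^c$. Take $\sigma=1/\log N$ and $J$ large to get the required bound for squarefree $n$. The general case follows from admissibility, since $\sum\tau(m)^2/m$ converges when $m$ runs over squarefull numbers.
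\end{proof}

We also need a weak form of the theorems of Shiu \cite{Shiu} and Nair--Tenenbaum \cite{NT}, for progressions that need not be primitive.

\begin{lem}\label{progression}
Let $F$ be admissible, let $T=\lfloor N^{1/10}\rfloor$ and let $1\le Q\le N^3$. Suppose that $0<|\ell+Qt|\le N^3$ for $1\le t\le T$, and put $g=(\ell,Q)$. Then
\[
\frac1T\sum_{1\le t\le T}F(|\ell+Qt|)\ll\tau(g)^2(\log\log N)^{O(1)}\cM(F).
\]
\end{lem}

\begin{proof}
Every $n\le N^3$ is a product of $O(1)$ factors, each of which is prime or at most $T^{1/4}$. Hence, as in \cite{Landreau}, there is an absolute constant $B$ such that
\begin{equation}\label{landreau}
\tau(n)^4\ll\sum_{d\mid n,\ d\le T^{1/4}}\tau(d)^B.
\end{equation}
Put $y=\exp(\log N/(\log\log N)^2)$. Write $|\ell+Qt|=gn$ and $n=a_0ab$. Here $b$ collects the prime factors of $n$ that exceed $y$, and $a_0$ collects the other prime factors that divide $g$. Then
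\[
F(gn)\le\tau(g)^2\tau(a_0)^2\tau(b)^2F(a).
\]

First consider the $t$ with $a_0a\le T^{1/4}$, and apply \eqref{landreau} to $b$. Given $a_0,a,d$, put $m=a_0ad\le T^{1/2}$. The condition $m\mid n$ confines $t$ to at most one class modulo $m$. On this class $\pm n/m$ runs through a progression with difference $Q/g$. By the upper bound sieve \cite[Theorem 2.2]{HR}, the number of $t$ for which $n/m$ has no prime factor up to $y$ is $\ll T\log\log N/(m\log y)$. The sums $\sum\tau(a_0)^2/a_0$ and $\sum\tau(d)^B/d$ are $(\log\log N)^{O(1)}$, since the primes of $a_0$ divide $g$ and those of $d$ lie in $(y,N]$. These $t$ therefore contribute an acceptable amount.

For every other $t$, the integer $n$ has a divisor $m\in(T^{1/4},T]$ with no prime factor above $y$. By Rankin's trick, the number of such $t$ is
\[
\ll T\cdot T^{-1/(4\log y)}\prod_{p\le y}\big(1-p^{-1+1/\log y}\big)^{-1}\ll T\exp\big(-\tfrac1{50}(\log\log N)^2\big).
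\]
Also $F(gn)\le\tau(g)^2\tau(n)^2F(1)$, and $\sum_t\tau(n)^4\ll T(\log N)^{O(1)}$ by \eqref{landreau}. Since $\cM(F)\ge F(1)/\log N$, Cauchy's inequality completes the proof.
\end{proof}

\subsection{Hausdorff measure and dimension}
For $X\subset\R^d$, the measure $\HH^f(X)$ is the limit as $\rho\to0$ of $\inf\sum_if(\diam B_i)$, the infimum being over countable covers of $X$ by balls of diameter at most $\rho$. We write $\HH^\sigma$ when $f(t)=t^\sigma$. The Hausdorff dimension of $X$ is $\inf\{\sigma:\HH^\sigma(X)=0\}$. The following facts are needed only for Corollary \ref{hausdorff}.

\begin{pro}\label{tools}
Let $f$ be as in Corollary \ref{hausdorff}, and put $g(t)=f(t)/t$.
\begin{itemize}
\item[(i)] {\rm(Hausdorff--Cantelli lemma.)} If $\sum f(\diam B_i)<\infty$, then $\HH^f(\limsup B_i)=0$.
\item[(ii)] {\rm(Cassels \cite[Chapter VII]{Cassels}.)} If $\psi\ge0$ and $\sum\psi(v)=\infty$, then for almost all $(\alpha,\beta)$ there are infinitely many $v\in\N$ with $\|\alpha v+\beta\|<\psi(v)$.
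\item[(iii)] {\rm(Mass transference principle \cite{BV1}.)} If $t_i\to0$ and $\limsup B(x_i,g(t_i))$ has full Lebesgue measure in $\R/\Z$, then $\HH^g(\limsup B(x_i,t_i))=\infty$.
\item[(iv)] {\rm(Slicing lemma \cite{BV2}.)} Let $X\subset\R^2$ be Borel. If $\HH^g(\{\alpha:(\alpha,\beta)\in X\})=\infty$ for a set of $\beta$ of positive Lebesgue measure, then $\HH^f(X)=\infty$.
\end{itemize}
\end{pro}

\section{Proof of Theorem \ref{measures}}

Throughout this section $N$ is large, $\varepsilon>0$ is arbitrarily small, and
\[
H=(\log N)^{1/90},\qquad A=H^{1/10},\qquad L=A^{1/4},\qquad U=N/H.
\]
Implied constants may depend on $\eta$, $\varepsilon$ and the test functions, but never on $\alpha$ or $\beta$.

\subsection{The lattice of the Bohr set}
Give $\R^2$ the supremum norm, and consider the lattice
\[
\Lambda:=\big\{z=\big(\ell/N^2,\ N(\alpha\ell-a)\big):\ \ell,a\in\Z\big\}
\]
of covolume $1/N$. We write $\ell=\ell(z)$, and $F(z)$ for $F(|\ell(z)|)$. Note that $\ell(z)\neq0$ when $0<|z|<N$. The sublattice $\Lambda_d:=\{z:d\mid\ell(z)\}$ has covolume $d/N$.

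Let $z_1$ be a shortest non-zero vector of $\Lambda$, with $q:=\ell(z_1)>0$, and put $Y=1/|z_1|$. By Minkowski's theorem, $Y\ge\sqrt N$. Aperiodicity implies that
\begin{equation}\label{aper}
\max\big(t/Y,\ \|\beta qt\|\big)>N^{-1+\eta}\qquad\text{for all }t\in\N .
\end{equation}
We call $\Z z_1$ the \emph{axis}, and put
\[
\Lambda':=\Lambda\setminus\Z z_1,\qquad \Lambda'(\rho):=\{z\in\Lambda':|z|\le\rho\}.
\]
Every $z\in\Lambda'$ satisfies $2|z|^2\ge|\det(z,z_1)|\ge1/N$. So a line through the origin contains $O(\rho\sqrt N)$ points of $\Lambda'(\rho)$. By Lemma \ref{lattice} it follows that, for every convex symmetric $K\subset[-\rho,\rho]^2$,
\begin{equation}\label{count}
\#(\Lambda'\cap\Lambda_d\cap K)\ll\frac{N\vol(K)}d+\rho\sqrt N,\qquad \#\Lambda'(\rho)\ll\rho^2N.
\end{equation}
The axis will be handled by cancellation, and the other points by the sieve.

\begin{lem}\label{axis}
Let $w(k,u)$ be supported on $ku\ll qY$. Suppose that $w$ is $O(1)$ and has variation $O(1)$ in each variable when the other is fixed. Then
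\[
\sum_{k,u\ge1,\ q\mid ku}w(k,u)e(\beta ku)\ll N^{1-\eta/2}.
\]
\end{lem}

\begin{proof}
Sorting by $d=(u,q)$ and using M\"obius inversion, we have
\[
\one_{q\mid ku}=\sum_{dd'\mid q}\mu(d')\,\one_{dd'\mid u}\,\one_{(q/d)\mid k}.
\]
There are $O(N^\varepsilon)$ terms. In each of them write $u=dd'u'$ and $k=qk'/d$. The phase becomes $\gamma k'u'$ with $\gamma=\beta qd'$, and $k'u'\le Z$ for some $Z\ll Y/d'$. We may assume that $Z\ge1$.

By Dirichlet's theorem there are coprime $b$ and $r\le N^{1-\eta}$ with $|r\gamma-b|\le N^{-1+\eta}$. Then \eqref{aper} gives $d'r>YN^{-1+\eta}$. Hence $Z/r\ll N^{1-\eta}$ and $Z\ll N^{2-2\eta}$. One of $k',u'$ is at most $\sqrt Z$. Summing over the other by parts and using \cite[Lemma 2.2]{Vaughan}, we bound the term by
\[
\ll\sum_{n\le\sqrt Z}\min\Big(\frac Zn,\frac1{\|\gamma n\|}\Big)\ll\Big(\frac Zr+\sqrt Z+r\Big)\log N\ll N^{1-\eta}\log N.\qedhere
\]
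\end{proof}

For $\cS\subset\Lambda'$, let $\cS^+$ be the set of $z\in\Lambda'$ for which some $z'\in\cS$ satisfies
\[
|z-z'|\le N^{-1/10}\quad\text{and}\quad\|\beta\ell(z-z')\|\le N^{-1/10}.
\]

\begin{lem}\label{transfer}
Let $F$ be admissible, let $N^{-1/20}\le\rho\ll1$ and let $(\log N)^{-3}\le\theta\le1$. If $\cS\subset\Lambda'(\rho)$ and $\#\cS^+\ll\theta\rho^2N$, then
\[
\sum_{z\in\cS}F(z)\ll\theta\rho^2N(\log N)^\varepsilon\cM(F).
\]
\end{lem}

\begin{proof}
Choose $1\le r\le N^{1/5}$ with $\|\beta qr\|\le N^{-1/5}$, and put $Q=qr$ and $T=\lfloor N^{1/10}\rfloor$. If $z'\in\cS$ and $1\le t\le T$, then $z'-trz_1\in\cS^+$. Lemma \ref{progression} therefore gives
\[
\sum_{z\in\cS}F(z)\le\sum_{z\in\cS^+}\frac1T\sum_{1\le t\le T}F(z+trz_1)\ll(\log\log N)^{O(1)}\cM(F)\sum_{z\in\cS^+}\tau\big((\ell(z),Q)\big)^2 .
\]
We have $\cS^+\subset\Lambda'(2\rho)$. For each fixed $j$, \eqref{count} shows that
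\[
\sum_{z\in\Lambda'(2\rho)}\tau\big((\ell(z),Q)\big)^j\ll\sum_{d\mid Q}\tau(d)^j\Big(\frac{\rho^2N}d+\rho\sqrt N\Big)\ll\rho^2N(\log\log N)^{O_j(1)}.
\]
By H\"older's inequality, the sum over $\cS^+$ is $\ll\theta^{1-2/j}\rho^2N(\log\log N)^{O_j(1)}$. It remains to take $j$ large.
\end{proof}

The choice $\cS=\Lambda'(\rho)$, $\theta=1$ is always allowed. So Lemma \ref{means} gives, for $1/\log N\le\rho\ll1$,
\begin{equation}\label{sums}
\sum_{z\in\Lambda'(\rho)}\big(\Delta(z)+\Delta^*(z)^2\big)\ll\rho^2N(\log N)^\varepsilon,\qquad
\sum_{z\in\Lambda'(\rho)}\frac{\Delta(z)}{|z|}\ll\rho N(\log N)^\varepsilon .
\end{equation}
For the second estimate, decompose $|z|$ dyadically, and use \eqref{count} and $\Delta(z)\ll N^\varepsilon$ when $|z|\le N^{-1/20}$.

\subsection{Resonant pairs}
Call a pair of integers $(u,v)$ \emph{resonant} if
\[
U/A\le u\le AU,\qquad |v|\le AN,\qquad \|u(\alpha v+\beta)\|\le Au/N^2 .
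\]
The next proposition defines the set $\cV_N$. It is the place where the reflection appears.

\begin{pro}\label{resonant}
There is a set $\cV_N\subset\Z$ with at most one element such that the number of resonant pairs with $v\notin\cV_N$ is $o(U)$. If $\cV_N=\{v_0\}$, then $\|r(\alpha v_0+\beta)\|\ll A^3/N^2$ for some positive integer $r\ll A^2$.
\end{pro}

\begin{proof}
Let $n_u$ be the number of resonant pairs with first entry $u$, and consider only those $u$ with $n_u\ge1$. Let $z_u$ be a shortest non-zero vector of $\Lambda_u$. By Minkowski's theorem,
\[
|z_u|\le\rho:=(A/H)^{1/2}=A^{-9/2}.
\]
Note that $\rho^2N=AU$. Let $z_u$ have parameters $\ell=ku$ and $a$. If $(u,v)$ is resonant, then $\beta\ell\equiv k\cdot u(\alpha v+\beta)-v(\alpha\ell-a)\pmod1$, and so
\begin{equation}\label{character}
\|\beta\ell(z_u)\|\le2A|z_u|.
\end{equation}

Two resonant pairs $(u,v)$ and $(u,v')$ give a point of $\Lambda_u$ with $\ell=u(v-v')$ and norm at most $2Au/N$. Since $8A^3<H$, any two points of $\Lambda_u$ with such norm have determinant less than $u/N$ in absolute value. All these points are therefore multiples of $z_u$, and
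\begin{equation}\label{multiplicity}
n_u\le1+\frac{4Au}{N|z_u|}.
\end{equation}

\emph{The case where $z_u$ lies on the axis.} Fix $d=(u,q)$. Then $z_u=\pm tz_1$ with $t=u/d$, so $t\le T_d:=\min(\rho Y,AU/d)$. By \eqref{character} we have $\|\beta qt\|\le2AT_d/Y$. Let $J$ be the number of these $t$. By Lemma \ref{multiples}, either $J\ll AT_d^2/Y$, or some $t_0\in\N$ satisfies $\max(t_0/Y,\|\beta qt_0\|)\le2AT_d/(JY)$. In view of \eqref{aper}, in both cases
\[
J\ll\frac{AT_d}Y\big(T_d+N^{1-\eta}\big).
\]
Also $n_u\le1+4AdY/N$ by \eqref{multiplicity}. The resonant pairs in this case therefore number
\[
\ll\sum_{d\mid q}\Big(\frac{AU}d+N^{1-\eta}\Big)\Big(A\rho+\frac{A^3}H\Big)\ll A^{-5/2}U\log\log N+N^{1-\eta/2}=o(U).
\]

\emph{The case where $z_u\in\Lambda'$.} A given $z$ equals $z_u$ for $O(\Delta(z)\log\log N)$ values of $u$. By \eqref{multiplicity} and \eqref{sums},
\[
\sum_u(n_u-1)\ll\frac{A^2}H\,\rho N(\log N)^\varepsilon=o(U).
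\]
So it suffices to count the values of $u$. By \eqref{character}, $z_u$ belongs to
\[
\cS:=\{z\in\Lambda'(\rho):\ \|\beta\ell(z)\|\le2A\rho\}.
\]
If $\#\cS^+\le U/A$, then Lemma \ref{transfer} with $\theta=A^{-2}$ shows that there are $O(U(\log N)^\varepsilon/A)$ values of $u$. We then take $\cV_N=\varnothing$.

Suppose now that $\#\cS^+>U/A$. Lift each $z\in\cS^+$ to the point $(z,\beta\ell-b)$, where $b$ is the integer nearest to $\beta\ell$. The lifts belong to a lattice of covolume $1/N$ in $\R^3$, and lie in the box $[-2\rho,2\rho]^2\times[-3A\rho,3A\rho]$. If they spanned $\R^3$, Lemma \ref{lattice} would give $\#\cS^+\ll A\rho^3N=A^{-5/2}U$, which is false. So they all satisfy one relation
\[
h_1\ell+h_2a+rb=0,\qquad h_1,h_2,r\in\Z,\quad \gcd(h_1,h_2,r)=1.
\]
The set $\cS^+$ is too large to lie on a line through the origin. Hence $r\ne0$, and we may take $r\ge1$.

It follows that $\cS^+$ lies in the sublattice of $\Lambda$ defined by $r\mid h_1\ell+h_2a$, which has index $r$. Put $\xi=h_1+h_2\alpha+r\beta$. For $z=(x,y)\in\cS^+$ we have
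\[
\big|\xi N^2x-(h_2/N)y\big|=r|\beta\ell-b|\le3Ar\rho .
\]
Let $\Gamma=\max(|\xi|N^2,|h_2|/N)$. The part of $[-2\rho,2\rho]^2$ where this inequality holds has area $\ll\rho^2/(1+\Gamma/(Ar))$. By Lemma \ref{lattice},
\[
\frac UA<\#\cS^+\ll\frac{AU}{r+\Gamma/A},\qquad\text{so that}\qquad r\ll A^2,\quad\Gamma\ll A^3 .
\]

Put $\cV_N=\{h_2/r\}\cap\Z$. The last assertion of the proposition holds because $|\xi|\ll A^3/N^2$. If $(u,v)$ is resonant and $rv\ne h_2$, then
\[
\alpha u(rv-h_2)\equiv r\cdot u(\alpha v+\beta)-u\xi\pmod1 .
\]
Thus $\ell=u(rv-h_2)$ gives a non-zero point of $\Lambda_u$ of norm $\ll A^3u/N\ll A^4/H$. So $|z_u|\ll A^4/H$. By \eqref{sums}, the number of such $u$ with $z_u\in\Lambda'$ is
\[
\ll(A^4/H)^2N(\log N)^\varepsilon=A^{-2}U(\log N)^\varepsilon=o(U).\qedhere
\]
\end{proof}

\subsection{Moving the divisors}
Let $\varphi\in C_c^\infty(\R)$, and let $W,V$ be functions with $\widehat W,\widehat V\in C_c^\infty(\R)$. We shall prove that
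\begin{equation}\label{goal}
\int\varphi\otimes W\otimes V\ d\mathfrak m_N^{\cV_N}\ \longrightarrow\ \widehat W(0)\widehat V(0)\int_0^\infty\varphi .
\end{equation}
This implies Theorem \ref{measures}. Indeed, choose such a product $\Theta\ge0$ that is positive on the closure of $B$. Our class of products is closed under multiplication by characters of $\R^3$. By L\'evy's continuity theorem, $\Theta\,d\mathfrak m_N^{\cV_N}$ converges weakly to $\Theta\,d\!\vol$ on $[0,\infty)\times\R^2$, and we may integrate $\one_B/\Theta$.

By linearity we may assume that $\varphi,W,V$ are real. Let $\varphi,\widehat W,\widehat V$ be supported in $[-C,C]$, where $C\ge1$. Poisson summation in $b$ gives
\begin{equation}\label{poisson}
\int\varphi\otimes W\otimes V\ d\mathfrak m_N^{\varnothing}=\frac1N\sum_{u\ge1}\sum_{k\in\Z}\varphi(u/N)\widehat V(k/N)\,c(ku),
\end{equation}
where, by Poisson summation in $v$,
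\begin{equation}\label{coefficient}
c(\ell):=\frac1N\sum_vW(v/N)e\big(\ell(\alpha v+\beta)\big)=e(\beta\ell)\sum_{a\in\Z}\widehat W\big(N(a-\alpha\ell)\big).
\end{equation}
Let $c_0(\ell)$ be the part of the first sum with $v\in\cV_N$. For a weight $w$, put
\[
S[w]:=\sum_{k,u\ge1}w(k,u)c(ku),\qquad S_0[w]:=\sum_{k,u\ge1}w(k,u)c_0(ku).
\]
Passing from $\varnothing$ to $\cV_N$ replaces $c$ by $c-c_0$ in \eqref{poisson}. The terms with $k=0$ give the limit in \eqref{goal}, and those with $k<0$ are conjugate to those with $k>0$. So we must show that
\[
S[w_*]-S_0[w_*]=o(N),\qquad\text{where } w_*(k,u):=\varphi(u/N)\widehat V(k/N).
\]

Fix a smooth non-decreasing function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $k,u>0$ put
\[
w(k,u):=w_*(k,u)\chi(Lku/N^2),\qquad w_H(k,u):=w(k/H,Hu),
\]
and extend both functions by zero. Then
\begin{equation}\label{four}
(S-S_0)[w_*]=(S-S_0)[w_*-w]+S[w-w_H]+(S-S_0)[w_H]-S_0[w-w_H].
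\end{equation}
We show that each of the four terms is $o(N)$.

The second expression in \eqref{coefficient} writes each of $S[w_*]$, $S[w]$ and $S[w_H]$ as a sum over points $z\in\Lambda$ with $|z|\le C^2$, and over factorisations $\ell(z)=ku$. Let $z_1=(x_1,y_1)$. The points on the axis contribute a sum over $q\mid ku$, with the weight multiplied by $\widehat W(-y_1ku/q)e(\beta ku)$. By Lemma \ref{axis} this contribution is $O(N^{1-\eta/2})$. Whenever we use the second expression we may therefore restrict to $z\in\Lambda'(C^2)$.

\subsubsection{Small products}
The weight $w_*-w$ is supported on $k,u\le CN$ with $ku\le2N^2/L$. Trivially $S_0[w_*-w]\ll N(\log L)/L$.

An integer $\ell$ has $O(\Delta(\ell)\log N)$ factorisations of this kind, and $O(\Delta(\ell)\log\log N)$ if $\ell\ge N^2(\log N)^{-3}$. For $\theta=2/L$ and for $\theta=(\log N)^{-3}$, the strip $\cS=\{z\in\Lambda'(C^2):|\ell(z)|\le\theta N^2\}$ satisfies $\#\cS^+\ll\theta N$, by \eqref{count}. Lemmas \ref{transfer} and \ref{means} give
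\[
S[w_*-w]\ll N(\log N)^\varepsilon\big(L^{-1}+(\log N)^{-2}\big)=o(N).
\]

\subsubsection{The shift}
For fixed $\ell$, let
\[
\psi(t)=w(\ell e^{-t},e^t)-w_H(\ell e^{-t},e^t).
\]
The two terms are translates of one another by $\log H$, so $\int\psi=0$. Moreover $\psi,\psi'\ll1$, and $\psi$ is supported in an interval of length $O(\log\log N)$. By Lemma \ref{oscillate},
\begin{equation}\label{shift}
S[w-w_H]\ll N^{1-\eta/2}+(\log\log N)^2\sum_{z\in\mathcal T}\Delta^*(z),
\end{equation}
where $\mathcal T$ is the set of $z\in\Lambda'(C^2)$ such that $\ell(z)=ku$ for some $1\le k,u\le CHN$.

We claim that $\#\mathcal T\ll N/H$. First, by \eqref{count}, the points of the form $jz'$ with $z'\in\Lambda$ and $j>H$ number $\ll\sum_{j>H}N/j^2\ll N/H$.

Next let $\omega^*(\ell)=\sum_p\min(\operatorname{ord}_p\ell,2)$. The function $F=(3/2)^{\omega^*}$ is admissible, and $\cM(F)\ll(\log N)^{1/2}$. By Lemma \ref{transfer}, the points with $\omega^*(\ell(z))>\frac32\log\log N$ number
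\[
\ll N(\log N)^{\frac12-\frac32\log\frac32+\varepsilon}\ll N(\log N)^{-1/10}.
\]

For each remaining point we use $\omega(k)+\omega(u)\le\omega^*(ku)$. One of the two factors, say $n$, has $\omega(n)\le\frac34\log\log N$. Since $\sum_{n\le x}(3/4)^{\omega(n)}\ll x(\log x)^{-1/4}$, the number of such $n\le CHN$ is
\[
\ll HN(\log N)^{\frac34\log\frac43-\frac14}\ll HN(\log N)^{-1/30}=N/H^2.
\]
For given $n$, the points in question lie in $\Lambda_n$ and in the rectangle $|x|\le CHn/N$, $|y|\le C^2$. If they span the plane, there are $O(H)$ of them by Lemma \ref{lattice}. If not, they are multiples of a single lattice point, and there are again $O(H)$ of them, since multipliers larger than $H$ have been removed. This proves the claim.

By Cauchy's inequality and \eqref{sums}, the right side of \eqref{shift} is $\ll NH^{-1/2}(\log N)^\varepsilon=o(N)$.

\subsubsection{The unbalanced sum}
We first note the crude bound
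\begin{equation}\label{crude}
\#\{(u,v):\ 1\le u\le N,\ |v|\le DN,\ \|u(\alpha v+\beta)\|\le D/N\}\ll D^2N(\log N)^2,
\end{equation}
valid uniformly for $D\ge1$. To prove it, take non-negative test functions $\varphi_1,W_1,V_1$ that are at least $1$ on $[-1,1]$. Apply \eqref{poisson} to $\varphi_1$, $W_1(\cdot/D)$ and $V_1(\cdot/D)$, and multiply by $N$. The dilation multiplies each of the two Fourier transforms by $D$ and shrinks its support. The terms with $k=0$ give $O(D^2N)$. The axis gives $O(D^2N^{1-\eta/2})$, by Lemma \ref{axis}. The other points give $O(D^2N(\log N)^{1+\varepsilon})$, by \eqref{sums} and $\tau(z)\ll\Delta(z)\log N$.

Now use the first expression in \eqref{coefficient}:
\[
(S-S_0)[w_H]=\frac1N\sum_{v\notin\cV_N}W(v/N)\sum_u\sum_kw_H(k,u)\,e\big(ku(\alpha v+\beta)\big).
\]
Only $U/(CL)\le u\le CU$ occur. For such $u$, the function $k\mapsto w_H(k,u)$ is smooth and supported in $[0,CHN]$, and its $j$th derivative is $O_j((L/(HN))^j)$. Hence, for every fixed $j$,
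\[
(S-S_0)[w_H]\ll_j H\sum_{U/(CL)\le u\le CU}\ \sum_{v\notin\cV_N}\Big(1+\frac{|v|}N+\frac{HN}L\|u(\alpha v+\beta)\|\Big)^{-j}.
\]
If the bracket is at most $L$, then $(u,v)$ is resonant, because $L^2/(HN)\le CL^3u/N^2\le Au/N^2$. By Proposition \ref{resonant}, these pairs contribute $o(HU)=o(N)$. By \eqref{crude} and a dyadic decomposition of the bracket, the other pairs contribute $O(HL^{2-j}N(\log N)^2)$. This is $o(N)$ when $j$ is large enough.

\subsubsection{The exceptional value of $v$}
If $\cV_N$ is empty then $S_0=0$. Otherwise Proposition \ref{resonant} gives $\alpha v_0+\beta=b/r+\gamma$, with $b\in\Z$, $r\ll A^2$ and $\gamma\ll A^3/N^2$. Let $\tilde w$ be $w$ or $w_H$. The function $\tilde w(k,u)e(\gamma ku)$ is supported in $[0,CHN]^2$ and has Lipschitz constant $(\log N)^{O(1)}/N$. Comparing the sum over each residue class modulo $r$ with an integral, we get
\begin{align*}
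\sum_{k,u}\tilde w(k,u)e\big(ku(\alpha v_0+\beta)\big)
={}&\frac1{r^2}\sum_{k_0,u_0\bmod r}e\Big(\frac{bk_0u_0}r\Big)\iint\tilde w(k,u)e(\gamma ku)\,dk\,du\\
&+O\big(N(\log N)^{O(1)}\big).
\end{align*}
The map $(k,u)\mapsto(k/H,Hu)$ preserves both area and the product $ku$. So the integral is the same for $w$ and $w_H$, and $S_0[w-w_H]\ll(\log N)^{O(1)}$.

All four terms in \eqref{four} are thus $o(N)$. This proves \eqref{goal}, and with it Theorems \ref{measures} and \ref{main}.\qed

\section{Proofs of the corollaries}

\subsection{Proof of Corollary \ref{criterion}}
If $\kappa(\alpha)<3$, then $\|\alpha\ell\|\gg\ell^{-2+\delta}$ for some $0<\delta<1$. So $(\alpha,\beta)$ is $\delta/4$-aperiodic at all large scales, uniformly in $\beta$. By Theorem \ref{main}, it suffices to show that \eqref{noreflection} holds for all $r$ if and only if $Q_N(s)\to0$ for all $s$.

Suppose that $Q_N(s)\gg1$ for infinitely many $N$. Then \eqref{heavy} gives $N\ll v\le2N$ and $r\ll1$ with $v^2\|r(\alpha v+\beta)\|\ll1$. Replacing $r$ by $2r$ when $v$ is even, we may assume that $r\equiv v\pmod2$. Some $r$ occurs infinitely often, and \eqref{noreflection} fails for it.

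Conversely, suppose that $v^2\|r(\alpha v+\beta)\|\le s$ for infinitely many positive $v\equiv r\pmod2$. Take $N=v$. Every odd multiple $u<v$ of $r$ satisfies $u\equiv v\pmod2$ and $\|u(\alpha v+\beta)\|\le s/N$. Hence $Q_N(s)\ge1/r-o(1)$ along this sequence.\qed

\subsection{Proof of Corollary \ref{algebraic}}
Roth's theorem gives $\kappa(\alpha)=2$. It is therefore enough to show that $\|r(\alpha v+\beta)\|\gg_r v^{-3/2}$ for large $v$.

If $1,\alpha,\beta$ are linearly independent over $\Q$, Schmidt's theorem \cite{Schmidt} states that $\|q_1\alpha+q_2\beta\|<|q_1q_2|^{-3/2}$ has only finitely many solutions in non-zero integers. We take $q_1=rv$ and $q_2=r$. Otherwise $d\beta=c_1\alpha+c_2$ for some integers $d\ge1$, $c_1$, $c_2$. Then $d\|r(\alpha v+\beta)\|\ge\|r(dv+c_1)\alpha\|$, and Roth's theorem applies.\qed

\subsection{Proof of Corollary \ref{short}}
Here $\beta=2\alpha M$, and aperiodicity holds as in the proof of Corollary \ref{criterion}. We may assume that $\theta<1$. If $Q_N(s)\gg1$ along some sequence, then \eqref{heavy} gives a positive integer $\ell=r(v+2M)\ll N^{1/\theta}$ with $\|\alpha\ell\|\ll N^{-2}$. This is impossible for large $N$ when $2\theta>\kappa-1$.

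If $2\theta<\kappa-1$, there is a sequence $q\to\infty$ with $\|q\alpha\|=o(q^{-2\theta})$. Take $N=\lceil q^\theta\rceil$, $M=\lfloor(q-N)/2\rfloor$ and $v=q-2M\in\{N,N+1\}$. Then $\|\alpha v+\beta\|=o(N^{-2})$. The pairs with $m+n=v$ give $R_N(s)\ge1-o(1)$ for every $s>0$, so the Poisson limit fails for $s<1/2$.\qed

\subsection{Proof of Corollary \ref{quantum}}
Here $\alpha=b/(2N)$, $\beta=-bc/N$ and $\alpha v+\beta=b(v-2c)/(2N)$.

(i) The denominator of $\alpha$ is $O(N)$. So a solution of \eqref{period} has $\alpha\ell=j\in\Z$ with $0<|j|\ll N^\eta$, and then $\|2cj\|\le N^{-1+\eta}$. Since $\kappa(c)<\infty$, this is impossible for small $\eta$ and large $N$.

Let $d$ be the denominator of $b$. If $Q_N(s)\gg1$ along some sequence, multiply the approximation in \eqref{heavy} by $2dN$. This gives $\|2rdbc\|\ll1/N$ with $r\ll1$, contrary to the irrationality of $c$.

(ii) Choose $K\ge1$ with $\|h/b\|\gg|h|^{-K}$ for all integers $h\ne0$, and put $\eta=1/(20K)$. Let $\mathcal E$ be the set of $N$ such that
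\[
\|2jN/b+2rc\|\le N^{-1/2}\quad\text{for some integers }\ 0<|j|\le N^{2\eta},\ \ 0\le r\le N^{2\eta}.
\]
For fixed $j$ and $r$, two such $N$ in $[X,2X]$ differ by $\gg X^{1/(2K)-2\eta}=X^{8\eta}$. Hence $\mathcal E$ has $O(X^{1-4\eta})$ elements up to $X$.

Let $N$ be large. A solution of \eqref{period} gives $|\ell-2jN/b|\ll N^{-1+\eta}$ with $0<|j|\ll N^\eta$, so that $N\in\mathcal E$. If $J_v\ge N/\log N$, then \eqref{heavy} gives $|rv-2rc-2jN/b|\ll(\log N)/N$ with $r,|j|\ll\log N$. Here $j\neq0$ because $v>N/\log N$, so again $N\in\mathcal E$. Outside $\mathcal E$, therefore, Theorem \ref{main} applies and $Q_N(s)\to0$.\qed

\subsection{Proof of Corollary \ref{hausdorff}}
The set $E$ is invariant under $\Z^2$, so we work in $[0,1]^2$.

Suppose first that the series converges. Then $f(t)\ll t^{5/3}$ for small $t$, by monotonicity. Take $\eta=1/4$, and let $E_0$ be the set of pairs for which \eqref{period} is soluble for infinitely many $N$. Let $X$ be a power of $2$. For given $\ell$, the pairs that satisfy \eqref{period} for some $N\in(X/2,X]$ are covered by $O(\ell^2X)$ balls of diameter $X^{-2+\eta}/\ell$. We have
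\[
\sum_{\ell\le X^{1+\eta}}\ell^2X\Big(\frac{X^{-2+\eta}}\ell\Big)^{5/3}\ll X^{-1+3\eta}=X^{-1/4},
\]
which is summable over $X$. So $\HH^f(E_0)=0$ by Proposition \ref{tools}(i).

By Corollary \ref{criterion}, every point of $E\setminus E_0$ satisfies $\|r(\alpha v+\beta)\|\le D/v^2$ for infinitely many $v$, with some fixed $r,D\in\N$. For given $r,D,v$ this inequality defines $O(v)$ strips of width $O(v^{-3})$. They are covered by $O(v^4)$ balls of diameter $v^{-3}$. Another application of Proposition \ref{tools}(i) gives $\HH^f(E)=0$.

Suppose now that the series diverges, and put $g(t)=f(t)/t$. Choose $\delta_v\in(0,1]$ tending to $0$ so slowly that $\sum\delta_vv\,g(v^{-3})=\infty$. Since $g(t)/t$ is non-increasing, we have $\sum v\,g(\delta_vv^{-3})=\infty$. Let
\[
E_1:=\{(\alpha,\beta):\ \|\alpha v+\beta\|<\delta_vv^{-2}\ \text{ for infinitely many }v\in\N\}.
\]
By Proposition \ref{tools}(ii) and Fubini's theorem, for almost every $\beta$ the intervals with centres $(a-\beta)/v$ and radii $g(\delta_vv^{-3})$ have a limsup set of full measure. By part (iii), the corresponding slice of $E_1$ has infinite $\HH^g$-measure. By part (iv), $\HH^f(E_1)=\infty$.

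Finally, let $(\alpha,\beta)\in E_1$ and take $N=v$ along the sequence in its definition. The pairs with $m+n=v$ give $R_N(s)\ge1-o(1)$ for every $s>0$. Hence $E_1\subset E$, and $\HH^f(E)=\infty$. The dimension is obtained by taking $f(t)=t^\sigma$ with $1<\sigma<2$.\qed

\begin{thebibliography}{99}

\bibitem{ALL} C. Aistleitner, G. Larcher and M. Lewko, \emph{Additive energy and the Hausdorff dimension of the exceptional set in metric pair correlation problems}, with an appendix by J. Bourgain, Israel J. Math. 222 (2017), 463--485.

\bibitem{BV1} V. Beresnevich and S. Velani, \emph{A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures}, Ann. of Math. (2) 164 (2006), 971--992.

\bibitem{BV2} V. Beresnevich and S. Velani, \emph{Schmidt's theorem, Hausdorff measures, and slicing}, Int. Math. Res. Not. (2006), Art. ID 48794.

\bibitem{BerryTabor} M. V. Berry and M. Tabor, \emph{Level clustering in the regular spectrum}, Proc. Roy. Soc. London Ser. A 356 (1977), 375--394.

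\bibitem{BT1} R. de la Bret\`eche and G. Tenenbaum, \emph{Oscillations localis\'ees sur les diviseurs}, J. Lond. Math. Soc. (2) 85 (2012), 669--693.

\bibitem{BT2} R. de la Bret\`eche and G. Tenenbaum, \emph{Sur la conjecture de Manin pour certaines surfaces de Ch\^atelet}, J. Inst. Math. Jussieu 12 (2013), 759--819.

\bibitem{Cassels} J. W. S. Cassels, \emph{An introduction to Diophantine approximation}, Cambridge University Press, 1957.

\bibitem{Erdos} P. Erd\H os, \emph{An asymptotic inequality in the theory of numbers}, Vestnik Leningrad. Univ. 15 (1960), no. 13, 41--49.

\bibitem{HR} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge Tracts in Mathematics 90, Cambridge University Press, 1988.

\bibitem{HB} D. R. Heath-Brown, \emph{Pair correlation for fractional parts of $\alpha n^2$}, Math. Proc. Cambridge Philos. Soc. 148 (2010), 385--407.

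\bibitem{Hooley} C. Hooley, \emph{On a new technique and its applications to the theory of numbers}, Proc. London Math. Soc. (3) 38 (1979), 115--151.

\bibitem{Landreau} B. Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. 21 (1989), 366--368.

\bibitem{MS} J. Marklof and A. Str\"ombergsson, \emph{Equidistribution of Kronecker sequences along closed horocycles}, Geom. Funct. Anal. 13 (2003), 1239--1280.

\bibitem{MY} J. Marklof and N. Yesha, \emph{Pair correlation for quadratic polynomials mod 1}, Compos. Math. 154 (2018), 960--983.

\bibitem{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998), 119--144.

\bibitem{Quad} \emph{Pair correlation of quadratic sequences at the mean spacing}, preprint, arXiv:2612.42214.

\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The pair correlation function of fractional parts of polynomials}, Comm. Math. Phys. 194 (1998), 61--70.

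\bibitem{Schmidt} W. M. Schmidt, \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. 125 (1970), 189--201.

\bibitem{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980), 161--170.

\bibitem{Truelsen} J. L. Truelsen, \emph{Divisor problems and the pair correlation for the fractional parts of $n^2\alpha$}, Int. Math. Res. Not. (2010), no. 16, 3144--3183.

\bibitem{Vaughan} R. C. Vaughan, \emph{The Hardy--Littlewood method}, second edition, Cambridge University Press, 1997.

\bibitem{Weyl} H. Weyl, \emph{\"Uber die Gleichverteilung von Zahlen mod. Eins}, Math. Ann. 77 (1916), 313--352.

\bibitem{Zelditch} S. Zelditch, \emph{Level spacings for integrable quantum maps in genus zero}, Comm. Math. Phys. 196 (1998), 289--318.

\end{thebibliography}

\end{document}
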